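\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\lo}{\flat}
\newcommand{\hi}{\sharp}

\title{\bf Posterior Isoperimetry via Convex Liftings and a Dimension-Free Spectral Gap for pCN in the Schr\"odinger Inverse Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

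\begin{document}
\maketitle

\begin{abstract}
The preconditioned Crank--Nicolson (pCN) algorithm is a standard sampler for Bayesian inverse problems. Its spectral gap is known to be stable under refinement of the discretization, but for nonlinear PDE models the available bounds decay exponentially in the sample size $N$. Nickl and Wang asked whether a polynomial bound is possible, and whether functional inequalities can be proved for such posteriors. We answer both questions for their Schr\"odinger model, after conditioning the prior on a set that depends on neither the data nor the ground truth. This conditioning changes the prior and the posterior by an exponentially small amount. For prior smoothness $\alpha>2$ and space dimension $d\leq3$, the conditioned posterior satisfies a Cheeger inequality of the same order as the Gaussian prior, and pCN has spectral gap at least $cN^{-2\alpha/(2\alpha+d)}$. Both bounds are uniform in the discretization dimension. The proof uses a convex lifting, a device from policy optimization in control. Pulling back a segment from the lifted space gives a descent direction at every incorrect potential, and we turn these directions into a vector field that rules out both energetic and entropic barriers.
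\end{abstract}

\tableofcontents

\section{Introduction}

Bayesian methods are widely used to recover a coefficient of a partial differential equation from noisy observations of its solution~\cite{stuart,nicklbook}. One places a Gaussian process prior on the coefficient, truncates it to $D$ dimensions, and explores the posterior by Markov chain Monte Carlo. A common choice is the preconditioned Crank--Nicolson (pCN) algorithm~\cite{cotter}, which needs one PDE solve per step and no gradients. Hairer, Stuart and Vollmer~\cite{hsv} proved that its spectral gap does not degenerate as $D\to\infty$.

Their theory keeps the data fixed. As the number $N$ of observations grows, the negative log-likelihood becomes a nonconvex function of size $N$, and a perturbation argument gives only a gap of $\exp(-CN)$. This loss can be real. Bandeira, Maillard, Nickl and Wang~\cite{bmnw} constructed regression models in which pCN needs exponential time from a worst-case start, even though the posterior is unimodal.

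Nickl and Wang~\cite{nw} obtained polynomial-time guarantees in a benchmark problem, the recovery of the potential in a steady-state Schr\"odinger equation. They first compute an accurate estimator, and then run a Langevin algorithm for a log-concave surrogate built around it. This avoids the global geometry of the posterior. In \cite[Section~1.2]{nw} they raise two questions about that geometry. The first is whether the bounds of~\cite{hsv} can be made polynomial in both $N$ and $D$. The second is whether functional inequalities can be verified for such posteriors without an exponential loss. In short: \textbf{Does pCN have a polynomial spectral gap in a nonlinear PDE inverse problem?}

Our approach comes from control theory. X.~Wang and Tang~\cite{wt} study nonconvex problems that become convex after one appends an auxiliary variable and changes coordinates. Their algorithm never uses this \emph{convex lifting}. Their analysis joins the current point to the optimum by a segment in the lifted space, and pulls the segment back to a feasible descent path. We apply this idea with the PDE solution as the auxiliary variable. It does not give a sampling result directly. The pulled-back path leaves the support of the prior, it need not decrease the prior energy, and descent alone does not exclude the entropic barriers of~\cite{bmnw}.

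\subsection{Our Contributions}

We work with the model and the prior of~\cite{nw}, and condition the prior on an explicit set $K$ defined by four inequalities. The set does not depend on the data or on the ground truth, and it carries all but an exponentially small part of the prior and posterior mass.
\begin{enumerate}
\item \textbf{Isoperimetry:} With high probability, the conditioned posterior satisfies a Cheeger inequality whose constant has the same order as that of the Gaussian prior (Theorem~\ref{thm:main}). There is no upper bound on $D$. In particular, the regime $D\asymp N$ considered in~\cite{bmnw} is covered.
\item \textbf{Spectral gap of pCN:} For every step size $\beta\leq N^{-\alpha/(2\alpha+d)}$, pCN has gap at least $c\beta^2$. This is the order of its gap when there are no data. Started from the conditioned prior, the chain mixes in $o(N^2)$ steps for every $D$ (Corollary~\ref{cor:mix}).
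\item \textbf{A descent field from the convex lifting:} We construct a Lipschitz vector field that decreases the misfit everywhere away from the truth and points into a bounded set of potentials (Theorem~\ref{thm:field}). The construction works for every regular link function and every $\alpha>2$.
\end{enumerate}
We do not prove a gap for the chain that is allowed to leave $K$. See Remark~\ref{rem:limits}.

\subsection{Related Work}

\paragraph{Spectral gaps for pCN.}
Dimension-independent gaps for a fixed likelihood were proved in~\cite{hsv} and extended in~\cite{rs,kimrao}. Andrieu, Lee, Power and Wang~\cite{alpw} gave explicit bounds for convex potentials. They combine isoperimetry with the overlap of nearby transition kernels, following Lov\'asz and Simonovits~\cite{ls}. We use the same scheme. Our work lies in proving isoperimetry without convexity, and in proving overlap up to the boundary of $K$.

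\paragraph{Posterior computation in nonlinear models.}
The localization method of~\cite{nw} was developed further in~\cite{bn,altmeyer,nicklbook}. It requires an initializer in a shrinking neighborhood of the truth. Such initializers have recently been constructed for Darcy flow~\cite{swang} and for parabolic equations~\cite{jambhale}. These results concern the posterior near the truth and do not exclude metastable states elsewhere. Our local convexity estimate is a variant of the one in~\cite{nw} that also uses the curvature of the prior.

\paragraph{Hidden convexity.}
The lifting in~\cite{wt} is adapted from extended convex lifting~\cite{zpt}, and the use of pulled-back segments builds on hidden convex optimization~\cite{fhh}. The relation $f=\Delta u/u$ behind our lifting is well known, and is used in~\cite{nw,ksv} to build estimators. Its infinitesimal form is related to the range invariance conditions of regularization theory~\cite{kns}. The passage from a drift condition and a local inequality to a global inequality follows Bakry, Barthe, Cattiaux and Guillin~\cite{bbcg}.

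\paragraph{Notation.}
Let $\cO\subset\mathbb{R}^d$, $d\leq3$, be a bounded smooth domain with normalized Lebesgue measure. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\cO)$. Let $(\lambda_k,\phi_k)$ be the Dirichlet eigenpairs of $-\Delta$, so that $\lambda_k\asymp k^{2/d}$. The space $\cH^s$ has norm $|h|_s^2=\sum_k\lambda_k^s\langle h,\phi_k\rangle^2$ and inner product $\langle\cdot,\cdot\rangle_s$. Let $E_k=\operatorname{span}(\phi_1,\ldots,\phi_k)$, and let $P_k$ be the orthogonal projection onto $E_k$. Recall that $\cH^2=H^2\cap H_0^1$, that $H^2$ is an algebra, and that $H^2\subset W^{1,4}\subset C^{1/4}(\overline\cO)$, the first embedding being compact. The symbols $c,C,\lesssim,\asymp$ refer to positive constants that never depend on $N$, $D$, $\beta$, $\theta_0$ or the data.

\section{Problem Formulation and Preliminaries}

\subsection{The Schr\"odinger Inverse Problem}

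Fix smooth boundary values $g>0$ and a link function $\Phi:\mathbb{R}\to(0,\infty)$. For $\theta\in C(\overline\cO)$, let $f_\theta=\Phi\circ\theta$ and let $u_\theta$ solve
\[
\Delta u=f_\theta u\ \text{ in }\cO,\qquad u=g\ \text{ on }\partial\cO.
\]
(The factor $1/2$ in front of $\Delta$ in~\cite{nw} is removed by dilating the domain.) The data $Z=(X_i,Y_i)_{i=1}^N$ are
\[
Y_i=u_{\theta_0}(X_i)+\varepsilon_i,
\]
where the $X_i$ are uniform on $\cO$, the $\varepsilon_i$ are standard normal, and all are independent. We write $r_\theta=u_\theta-u_{\theta_0}$ and
\[
\ell(\theta)=\frac12\sum_{i=1}^N\big(Y_i-u_\theta(X_i)\big)^2 .
\]
Given a smoothness parameter $\alpha$, put
\[
\delta=N^{-\alpha/(2\alpha+d)},\qquad n=N\delta^2=N^{d/(2\alpha+d)},\qquad \kappa=\frac{2}{\alpha+2}.
\]
Note that $\delta=n^{-\alpha/d}$. The prior $\Pi$ is the Gaussian measure on $E_D$ with density proportional to $\exp(-n|\theta|_\alpha^2/2)$. The posterior $\Pi(\cdot\mid Z)$ has density proportional to $\exp(-H)$, where
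\[
H(\theta)=\ell(\theta)+\frac n2|\theta|_\alpha^2.
\]
We regard $E_D$ as a Euclidean space with norm $|\cdot|_\alpha$. Gradients of functions on $E_D$ refer to this norm.

\subsection{Technical Assumptions}

\begin{assumption}\label{as:model}
We have $\alpha>2$. The link $\Phi$ is smooth, $\Phi'>0$, and every derivative of $\Phi$ of positive order is bounded.
\end{assumption}

\begin{assumption}\label{as:truth}
For a given $S\geq1$, we have $|\theta_0|_\alpha\leq S$ and $|\theta_0-P_D\theta_0|_{-2}\leq S\delta$.
\end{assumption}

The regular link functions of~\cite{nw} satisfy Assumption~\ref{as:model}. The second condition in Assumption~\ref{as:truth} bounds the discretization bias. It follows from the first when $D\geq Cn^{\alpha/(\alpha+2)}$. Assumption~\ref{as:model} gives $2\kappa<1$ and $n=o(\sqrt N)$. We will often use the interpolation inequalities
\begin{equation}\label{eq:interp}
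\|h\|\leq|h|_{-2}^{1-\kappa}|h|_\alpha^{\kappa},\qquad
\|h\|_\infty\lesssim|h|_2\leq|h|_{-2}^{1-2\kappa}|h|_\alpha^{2\kappa}.
\end{equation}

\subsection{Preliminaries on the Forward Map and Its Convex Lifting}

Let $V_\theta$ be the inverse of $f_\theta-\Delta$ with zero boundary values. Subtracting the equations for $u_\theta$ and $u_\vartheta$ gives
\begin{equation}\label{eq:resolvent}
u_\theta-u_\vartheta=-V_\theta[(f_\theta-f_\vartheta)u_\vartheta].
\end{equation}
By the implicit function theorem, $\theta\mapsto u_\theta$ is smooth from $C(\overline\cO)$ to $H^2$. Its derivatives are
\begin{equation}\label{eq:derivs}
\begin{aligned}
u_\theta'[h]&=-V_\theta[\Phi'(\theta)u_\theta h],\\
u_\theta''[h,k]&=-V_\theta\big[\Phi''(\theta)u_\theta hk+\Phi'(\theta)\big(h\,u_\theta'[k]+k\,u_\theta'[h]\big)\big].
\end{aligned}
\end{equation}
The following estimates are standard. A proof is given in Appendix~\ref{app:pde}.

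\begin{lemma}\label{lem:pde}
Let $\theta,\vartheta,h\in C(\overline\cO)$. The following bounds hold with constants depending on $M$.
\begin{enumerate}
\item If $\|\theta\|,\|\vartheta\|\leq M$, then
\begin{gather*}
|u_\theta-u_\vartheta|_2\lesssim\|\theta-\vartheta\|,\qquad |u'_\theta[h]|_2\lesssim\|h\|,\qquad \|u'_\theta[h]-u'_\vartheta[h]\|\lesssim\|\theta-\vartheta\|\|h\|,\\
\|u''_\theta[h,h]\|\lesssim\|h\|^2,\qquad |u''_\theta[h,h]|_2\lesssim\|h\|\|h\|_\infty.
\end{gather*}
\item If $\|\theta\|_\infty\leq M$, then $u_\theta\asymp1$ and $\|\nabla u_\theta\|_\infty\lesssim1$.
\item If $|\theta|_2,|\vartheta|_2\leq M$, then $\|u'_\theta[h]\|\asymp|h|_{-2}$ and $\|u_\theta-u_\vartheta\|\asymp|\theta-\vartheta|_{-2}$.
\end{enumerate}
\end{lemma}

We now describe the lifting. Append the solution $u$ to the potential $f$, and change coordinates by $(f,u)\mapsto(p,u)=(fu,u)$. This maps the set of positive potentials paired with their solutions bijectively onto the convex set
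\[
\{(p,u):p>0,\ u>0,\ \Delta u=p,\ u|_{\partial\cO}=g\}.
\]
The misfit $\|u-u_{\theta_0}\|^2$ is convex on this set. Write $f,u$ for $f_\theta,u_\theta$, and $f_0,u_0$ for $f_{\theta_0},u_{\theta_0}$. The segment between the two lifted points pulls back to
\[
f^{(t)}=\frac{(1-t)fu+tf_0u_0}{(1-t)u+tu_0},\qquad t\in[0,1].
\]
At each point of $\cO$, this is a convex combination of $f$ and $f_0$. Its initial velocity is $(f_0-f)w$, where $w=u_0/u$. In the variable $\theta$, and with $e=\theta-\theta_0$, the velocity is
\begin{equation}\label{eq:h}
h_\theta=\frac{(f_0-f)w}{\Phi'(\theta)}=-m_\theta e,\qquad
m_\theta=\frac{w}{\Phi'(\theta)}\int_0^1\Phi'(\theta_0+te)\,\ud t.
\end{equation}
For $\theta,\theta_0\in\cH^2$ we have $h_\theta\in\cH^2$, and \eqref{eq:resolvent} and \eqref{eq:derivs} give
\begin{equation}\label{eq:newton}
u'_\theta[h_\theta]=-r_\theta.
\end{equation}
Suppose $\theta,\theta_0$ range over a uniformly bounded set. Then Lemma~\ref{lem:pde} shows that $m_\theta\asymp1$, that $\theta\mapsto m_\theta$ is Lipschitz in the uniform norm, and hence that $\|m_\theta-1\|_\infty\lesssim\|e\|_\infty$. If they range over a bounded subset of $\cH^2$, then also $\|m_\theta\|_{H^2}\lesssim1$.

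\section{Algorithm and Main Results}

\subsection{Algorithm Design}

Let $J=\min\{D,\lceil n\rceil\}$. Split $\theta\in E_D$ into its low and high frequencies, $\theta^\lo=P_J\theta$ and $\theta^\hi=\theta-\theta^\lo$. Put
\[
Q(\theta)=\|\Delta f_\theta\|^2.
\]
Given radii $R,R_0,R_1,R_2$, define
\begin{equation}\label{eq:K}
K=\big\{\theta\in E_D:\ \|\theta^\lo\|_\infty\leq R_0,\ \ Q(\theta^\lo)\leq R_1,\ \ |\theta^\lo|_\alpha\leq R_2,\ \ \|\theta^\hi\|\leq R\delta\big\}.
\end{equation}
The last condition is vacuous when $D\leq\lceil n\rceil$. Let $\mu=\Pi(\cdot\mid Z,K)$ be the posterior of the conditioned prior $\Pi(\cdot\mid K)$. Algorithm~\ref{alg:pcn} is the usual pCN algorithm for $\mu$. We denote its proposal kernel by $\sq$ and its transition kernel by $\sP$. The kernel $\sq$ is $\Pi$-reversible, so $\sP$ is $\mu$-reversible.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{pCN for the conditioned prior}\label{alg:pcn}
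Input: a step size $\beta\in(0,1)$ and a point $\theta(0)\in K$.\;
\For{$k=0,1,2,\ldots$}{
Draw $\xi\sim\Pi$ and set $\theta'=\sqrt{1-\beta^2}\,\theta(k)+\beta\xi$.\;
With probability $\mathbf{1}_K(\theta')\min\{1,\exp(\ell(\theta(k))-\ell(\theta'))\}$, set $\theta(k+1)=\theta'$.\;
Otherwise set $\theta(k+1)=\theta(k)$.\;
}
\end{algorithm}

\subsection{Isoperimetry and Mixing Guarantees}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{as:model} hold and fix $S\geq1$. For every sufficiently large $R$ there are constants $R_0,R_1,R_2,D_0,N_0,c,C$, depending only on $\cO,g,\Phi,\alpha,S,R$, with the following properties. The set $K$ contains every $\theta\in E_D$ with $|\theta^\lo|_\alpha\leq R$ and $\|\theta^\hi\|\leq R\delta$. If $N\geq N_0$, $D\geq D_0$ and Assumption~\ref{as:truth} holds, then with probability at least
\[
1-C\exp\big(-cN^{2d/((\alpha+2)(2\alpha+d))}\big)
\]
over the data, we have:
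\begin{enumerate}
\item $\Pi(K^c)\leq\exp(-n)$ and $\|\mu-\Pi(\cdot\mid Z)\|_{\mathrm{TV}}\leq\exp(-n)$.
\item For every Lipschitz function $F:E_D\to\mathbb{R}$,
\begin{equation}\label{eq:cheeger}
\inf_{b\in\mathbb{R}}\int|F-b|\,\ud\mu\leq\frac{C}{\sqrt n}\int|\nabla F|_\alpha\,\ud\mu.
\end{equation}
\item For every $\beta\in(0,\delta]$, the spectrum of $\sP$ on the mean-zero functions in $L^2(\mu)$ lies in $[0,1-c\beta^2]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:mix}
Take $\beta=\delta$. On the event of Theorem~\ref{thm:main}, the law of $\theta(k)$ is within total variation distance $\epsilon+\exp(-n)$ of the unconditioned posterior $\Pi(\cdot\mid Z)$ in each of the following cases:
\begin{enumerate}
\item $\theta(0)\sim\Pi(\cdot\mid K)$ and $k\geq CN^{2\alpha/(2\alpha+d)}\big(N+\ln(1/\epsilon)\big)$.
\item $\theta(0)$ is any point of $K$ and $k\geq CN^{2\alpha/(2\alpha+d)}\big(N+D\ln N+n|\theta(0)|_\alpha^2+\ln(1/\epsilon)\big)$.
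\end{enumerate}
\end{corollary}

Since $|\theta|_\alpha^2\leq R_2^2+\lambda_D^\alpha R^2$ on $K$, the worst-case mixing time is polynomial in $N$ and $D$. We compare these statements with the closest results.
\begin{itemize}
\item The gap in~\cite{hsv} is independent of $D$, but its dependence on $N$ is implicit. As explained in~\cite{nw}, direct verification of its hypotheses loses a factor exponential in $N$. Theorem~\ref{thm:main} keeps the independence of $D$ and gives a gap of order at least $N^{-2\alpha/(2\alpha+d)}$. For comparison, when $\ell=0$ and $K=E_D$ the gap is exactly $1-\sqrt{1-\beta^2}\asymp\beta^2$.
\item The guarantee in~\cite{nw} requires $D\lesssim n$, a sufficiently large integer $\alpha$, an initializer, and a likelihood modified outside a shrinking, data-dependent region. Here $D$ has no upper bound, any $\alpha>2$ is allowed, and the likelihood is unchanged. The set $K$ is not a small neighborhood of the truth, since it contains $P_J\theta$ for every $\theta$ with $|\theta|_\alpha\leq R$.
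\item The examples in~\cite{bmnw} show that unimodality does not imply fast mixing. Inequality~\eqref{eq:cheeger} shows that the Schr\"odinger posterior has no bottleneck in $K$, whether energetic or entropic.
\end{itemize}

\begin{remark}\label{rem:limits}
The conditioning is used in the proof. We do not know whether the unconditioned posterior has metastable states of exponentially small mass outside $K$. The radius $R_2$ and the constants come from a compactness argument and are not explicit. As in~\cite{hsv}, we count steps of the chain with exact likelihood evaluations.
\end{remark}

\section{Outline of the Analysis and Proof of the Main Theorem}

The proof has three parts.
\begin{enumerate}
\item From the convex lifting, we construct a descent field for the noiseless misfit.
\item We transport posterior mass along this field into a region where $H$ is strongly convex. This gives~\eqref{eq:cheeger}.
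\item We use the same field to show that pCN moves with constant probability from every point of $K$. Together with~\eqref{eq:cheeger}, this gives the gap.
\end{enumerate}
The first part is deterministic and does not involve $N$ or $D$. We state it here and prove it in Section~\ref{sec:field}. Write $\BB_R=\{\theta\in\cH^\alpha:|\theta|_\alpha\leq R\}$ and
\[
\cK=\{\theta\in\cH^2:\|\theta\|_\infty\leq R_0,\ Q(\theta)\leq R_1\}.
\]

\begin{theorem}\label{thm:field}
Let $R\geq S\geq1$. There are constants $R_0$, $R_1$, $R_2\geq R+1$, $D_0$, $\gamma\in(0,1/2]$, $c$ and $C$ such that $\cK$ is bounded in $\cH^2$ and
\begin{equation}\label{eq:margin}
\|\theta\|_\infty\leq R_0-1,\qquad Q(\theta)\leq R_1-2\qquad\text{for all }\theta\in\BB_R.
\end{equation}
Moreover, for every $\theta_0\in\BB_S$ there is a map $z:\cK\to E_{D_0}+\{t\theta_0:0\leq t\leq1\}$ such that, for all $\theta,\vartheta\in\cK$:
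\begin{enumerate}
\item $\|z(\theta)\|_\infty\leq R_0-c$ and $|z(\theta)|_\alpha\leq R_2-1$;
\item $Q'(\theta)[z(\theta)-\theta]\leq\gamma(R_1-1-Q(\theta))$;
\item $\langle r_\theta,u'_\theta[z(\theta)-\theta]\rangle\leq-c|\theta-\theta_0|_{-2}^2$ and $|z(\theta)-\theta|_{-2}\leq C|\theta-\theta_0|_{-2}$;
\item $|z(\theta)-z(\vartheta)|_\alpha\leq C\|\theta-\vartheta\|_\infty$.
\end{enumerate}
\end{theorem}

We use these radii in~\eqref{eq:K}. The inclusion claimed in Theorem~\ref{thm:main} then follows from~\eqref{eq:margin}. In the rest of this section, $N$ is sufficiently large and $D\geq D_0$.

\subsection{The Discretized Descent Field}

Put $K^\lo=\cK\cap E_J\cap\BB_{R_2}$. For $\theta$ with $\theta^\lo\in K^\lo$, define
\[
v=v(\theta)=P_Jz(\theta^\lo)-\theta^\lo\in E_J,\qquad \rho=\rho(\theta)=|\theta^\lo-\theta_0|_{-2}+\delta.
\]
Assumption~\ref{as:truth} and the choice of $J$ give
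\begin{equation}\label{eq:bias}
|\theta_0-P_J\theta_0|_{-2}\lesssim\delta.
\end{equation}
Since $J\geq D_0$, the difference $z-P_Jz$ equals $t(\theta_0-P_J\theta_0)$ for some $t\in[0,1]$. By~\eqref{eq:interp}, its $\cH^2$ norm is $O(\delta^{1-2\kappa})=o(1)$. Theorem~\ref{thm:field} and Part~3 of Lemma~\ref{lem:pde} therefore show that $v$ is bounded and $C$-Lipschitz in $|\cdot|_\alpha$, and that
\begin{gather}
\|\theta^\lo+v\|_\infty\leq R_0-c,\qquad|\theta^\lo+v|_\alpha\leq R_2-1,\qquad Q'(\theta^\lo)[v]\leq\gamma\big(R_1-\tfrac12-Q(\theta^\lo)\big),\label{eq:inward}\\
|v|_{-2}\lesssim\rho,\qquad\langle r_{\theta^\lo},u'_{\theta^\lo}[v]\rangle\leq-c\rho^2+C\delta^2.\label{eq:descent}
\end{gather}
The next lemma says that a step along $v$ stays feasible under a small perturbation.

\begin{lemma}\label{lem:inward}
There is $c_*>0$ with the following property. Let $\theta\in K^\lo$, $t\in(0,1]$ and $k\in E_J$. If each of
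\[
\|k\|_\infty,\qquad|Q'(\theta)[k]|,\qquad|\langle\theta,k\rangle_\alpha|,\qquad|tv+k|_\alpha^2
\]
is at most $c_*t$, then $\theta+tv+k\in K^\lo$.
\end{lemma}
\begin{proof}
Write $\theta'=\theta+tv+k$. By~\eqref{eq:inward}, $\|\theta'\|_\infty\leq R_0-ct+c_*t$ and
\[
|\theta'|_\alpha^2\leq|\theta+tv|_\alpha^2+3c_*t\leq(R_2-t)^2+3c_*t\leq R_2^2-t+3c_*t.
\]
The first two derivatives of $Q$ are bounded on bounded subsets of $\cH^2$. Hence
\[
Q(\theta')\leq(1-t\gamma)Q(\theta)+t\gamma\big(R_1-\tfrac12\big)+Cc_*t\leq R_1-\tfrac12t\gamma+Cc_*t.
\]
All three constraints hold when $c_*$ is small.
\end{proof}

\subsection{Derivatives of the Likelihood}

For $G\in\cH^2$, put $\|G\|_*^2=\|G\|^2+\delta^{2\kappa}|G|_2^2$. Let $\cE$ be the event that, for all $G\in\cH^2$,
\[
\Big|\frac1N\sum_{i=1}^N\varepsilon_iG(X_i)\Big|\leq\delta\|G\|_*,\qquad
\Big|\frac1N\sum_{i=1}^NG(X_i)-\int_\cO G\Big|\leq\delta\|G\|_*.
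\]
The following lemma is proved in Appendices~\ref{app:event} and~\ref{app:mass}.

\begin{lemma}\label{lem:event}
If $R$ is sufficiently large, then the event that both $\cE$ and Part~1 of Theorem~\ref{thm:main} hold has at least the probability stated in that theorem.
\end{lemma}

From now on we assume that $\cE$ holds. Since $H^2$ is an algebra embedded in $L^\infty$, we have $\|G_1G_2\|_*\lesssim|G_1|_2\|G_2\|_*$. Hence, for $G_1,G_2\in\cH^2$ and $\iota\in\{0,1\}$,
\begin{equation}\label{eq:emp}
\Big|\frac1N\sum_{i=1}^N\big(G_1(X_i)-\iota\varepsilon_i\big)G_2(X_i)-\langle G_1,G_2\rangle\Big|\lesssim\delta\,(|G_1|_2+\iota)\,\|G_2\|_*.
\end{equation}

\begin{lemma}\label{lem:lik}
Let $\theta,h\in E_D$. If $\theta^\lo\in K^\lo$ and $\|\theta^\hi\|\leq2R\delta$, then
\begin{align}
|\ell'(\theta)[h]|&\lesssim N\rho\|h\|,\label{eq:lip}\\
\ell'(\theta)[v]&\leq-cN\rho^2+Cn,\label{eq:drift}\\
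\ell''(\theta)[h,h]&\geq cN|h|_{-2}^2-CN\rho\,\delta^{-2\kappa}\big(|h|_{-2}^2+\delta^2|h|_\alpha^2\big).\label{eq:hess}
\end{align}
If only $\|\theta\|\leq R_0+2$, then
\begin{equation}\label{eq:crude}
|\ell(\theta)-\ell(\theta_0)|\lesssim N,\qquad|\ell''(\theta)[h,h]|\lesssim N\|h\|_\infty^2.
\end{equation}
\end{lemma}
\begin{proof}
With all functions evaluated at $X_i$, we have
\begin{gather*}
\ell(\theta)-\ell(\theta_0)=\sum_i\big(\tfrac12r_\theta-\varepsilon_i\big)r_\theta,\qquad
\ell'(\theta)[h]=\sum_i(r_\theta-\varepsilon_i)u'_\theta[h],\\
\ell''(\theta)[h,h]=\sum_iu'_\theta[h]^2+\sum_i(r_\theta-\varepsilon_i)u''_\theta[h,h].
\end{gather*}
Lemma~\ref{lem:pde} gives $|r_\theta|_2\lesssim1$, and \eqref{eq:crude} follows from that lemma and~\eqref{eq:emp}.

Under the first hypothesis, Lemma~\ref{lem:pde} also gives
\[
\|r_\theta-r_{\theta^\lo}\|\lesssim\delta,\quad\|r_\theta\|\lesssim\rho,\quad
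\|u'_\theta[h]-u'_{\theta^\lo}[h]\|\lesssim\delta\|h\|,\quad\|u'_\theta[h]\|_*\lesssim|h|_{-2}+\delta^\kappa\|h\|.
\]
By~\eqref{eq:emp},
\[
\frac1N\ell'(\theta)[h]=\langle r_{\theta^\lo},u'_{\theta^\lo}[h]\rangle+O\big(\delta|h|_{-2}+\delta^{1+\kappa}\|h\|+\delta\rho\|h\|\big).
\]
This proves~\eqref{eq:lip}. For $h=v$ we have $\|v\|\lesssim1$, and \eqref{eq:interp} and \eqref{eq:descent} give $\|v\|\lesssim\rho^{1-\kappa}\leq\delta^{-\kappa}\rho$. The error term is then $O(\delta\rho)$. Now \eqref{eq:drift} follows from~\eqref{eq:descent} and Young's inequality.

For~\eqref{eq:hess}, normalize $|h|_{-2}^2+\delta^2|h|_\alpha^2=1$. Then $\|h\|\leq\delta^{-\kappa}$ and $\|h\|_\infty\lesssim\delta^{-2\kappa}$, so
\[
\|u'_\theta[h]\|_*\lesssim1,\qquad|u'_\theta[h]|_2\lesssim\delta^{-\kappa},\qquad\|u''_\theta[h,h]\|_*\lesssim\delta^{-2\kappa}.
\]
Also $\|u'_\theta[h]\|^2\geq c|h|_{-2}^2-C\delta^{2-2\kappa}$. Two applications of~\eqref{eq:emp} give
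\[
\frac1N\ell''(\theta)[h,h]\geq c|h|_{-2}^2-C\big(\delta^{2-2\kappa}+\delta^{1-\kappa}+\rho\delta^{-2\kappa}+\delta^{1-2\kappa}\big).
\]
Since $\rho\geq\delta$, this proves~\eqref{eq:hess}.
\end{proof}

\subsection{The Isoperimetric Inequality}

We first move mass along $v$. Because $v$ acts on only $J\leq2n$ coordinates, the entropic cost of doing so is $O(n)$ for every $D$.

\begin{lemma}\label{lem:lyap}
There are constants $c_1,C_1$ such that every nonnegative Lipschitz function $F$ satisfies
\[
\int F\,(c_1N\rho^2-C_1n)\,\ud\mu\leq C_1\int|\nabla F|_\alpha\,\ud\mu.
\]
\end{lemma}
\begin{proof}
Let $T_t(\theta)=\theta+tv(\theta)$. By Lemma~\ref{lem:inward} with $k=0$, we have $T_t(K)\subseteq K$ for small $t>0$. The map $T_t$ leaves $\theta^\hi$ unchanged. On $K^\lo$ it satisfies $|T_t\theta-T_t\vartheta|_\alpha\geq(1-Ct)|\theta-\vartheta|_\alpha$. It is therefore injective and multiplies volumes by at least $(1-Ct)^J$. Consequently,
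\[
\int_KF\exp(-H)\geq(1-Ct)^J\int_K\big(F\exp(-H)\big)\circ T_t,
\]
with equality at $t=0$. We differentiate at $t=0^+$, using Rademacher's theorem and dominated convergence on the compact set $K$. This gives
\[
\int F\,\big(-H'(\theta)[v]-CJ\big)\,\ud\mu\leq\int|\nabla F|_\alpha|v|_\alpha\,\ud\mu.
\]
Finally, $H'(\theta)[v]=\ell'(\theta)[v]+n\langle\theta^\lo,v\rangle_\alpha\leq-cN\rho^2+Cn$ by~\eqref{eq:drift}.
\end{proof}

\begin{proof}[Proof of Part 2 of Theorem~\ref{thm:main}]
Choose a constant $L$ such that $c_1L^2\geq C_1+1$ and $L-1$ exceeds the constant in~\eqref{eq:bias}. Let
\[
B=\big\{\theta\in E_D:\ |\theta^\lo|_\alpha\leq R_2,\ \ |\theta^\lo-\theta_0|_{-2}\leq(L-1)\delta,\ \ \|\theta^\hi\|\leq R\delta\big\}.
\]
This is a convex body with $P_J\theta_0$ in its interior. By~\eqref{eq:interp}, $|\theta^\lo-\theta_0|_2=o(1)$ uniformly on $B$. Thus \eqref{eq:margin} gives $B\subseteq K$, and so $B=\{\theta\in K:\rho\leq L\delta\}$. On $B$ we have $\rho\delta^{-2\kappa}=o(1)$, and \eqref{eq:hess} yields
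\[
H''(\theta)[h,h]\geq\frac n2|h|_\alpha^2.
\]

We use the following consequence of the Bakry--Ledoux inequality~\cite{bl}. If a probability measure $\nu$ on a convex body has density $\exp(-U)$ with $U$ being $\sigma$-strongly convex, and $b$ is a $\nu$-median of a Lipschitz function $F$, then $\int|F-b|\,\ud\nu\leq2\sigma^{-1/2}\int|\nabla F|\,\ud\nu$. Applied to $\mu(\cdot\mid B)$, it gives
\[
\int_B|F-b|\,\ud\mu\lesssim n^{-1/2}\int_B|\nabla F|_\alpha\,\ud\mu.
\]
The weight in Lemma~\ref{lem:lyap} is at least $n$ on $K\setminus B$ and at least $-C_1n$ on $B$. Applying that lemma to $|F-b|$ gives
\[
\int_{K\setminus B}|F-b|\,\ud\mu\leq\frac{C_1}{n}\int|\nabla F|_\alpha\,\ud\mu+C_1\int_B|F-b|\,\ud\mu.
\]
The last two displays imply~\eqref{eq:cheeger}.
\end{proof}

\subsection{The Spectral Gap}

Fix $\beta\leq\delta$, and put $a=\sqrt{1-\beta^2}$ and $s=\beta/\sqrt n$. Then
\begin{equation}\label{eq:s}
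s\leq N^{-1/2}\leq\delta,\qquad sn=o(1),\qquad 1-a\leq\beta^2=s^2n.
\end{equation}
The proposal from $\theta$ is $a\theta+s\zeta$, where $\zeta$ is a standard Gaussian vector in $(E_D,|\cdot|_\alpha)$. At a corner of $K$, most proposals might be rejected. The next lemma rules this out.

\begin{lemma}\label{lem:move}
If $R$ is sufficiently large, there are constants $p,C_2>0$ such that $\sq(\theta,\Gamma_\theta)\geq p$ for every $\theta\in K$, where $\Gamma_\theta=\{\theta'\in K:\ell(\theta')\leq\ell(\theta)+C_2\}$.
\end{lemma}
\begin{proof}
We first record some bounds on the independent vectors $\zeta^\lo$ and $\zeta^\hi$. As random fields on $\cO$, both vanish on the boundary. Their increments have variance at most
\[
\sup_{|h|_\alpha\leq1}\big(h(x)-h(y)\big)^2\lesssim|x-y|^{1/2}.
\]
By Dudley's entropy bound~\cite[Section~2.3]{gn}, their expected uniform norms are bounded. Moreover,
\[
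\mathbb{E}|\zeta^\lo|_\alpha^2=J\leq2n,\qquad\mathbb{E}\|\zeta^\hi\|^2=\sum_{J<k\leq D}\lambda_k^{-\alpha}\lesssim n\delta^2,
\]
where the last constant does not depend on $R$. The variables $Q'(\theta^\lo)[\zeta^\lo]$ and $\langle\theta^\lo,\zeta^\lo\rangle_\alpha$ have bounded variance. High-frequency vectors satisfy $\|h\|\lesssim\delta|h|_\alpha$, so by~\eqref{eq:lip} the variable $\ell'(\theta)[\zeta^\hi]$ has standard deviation $O(N\rho\delta)$.

For a constant $M$, define subsets of the low- and high-frequency spaces by
\begin{align*}
A^\lo&=\big\{x:\ \|x\|_\infty,\,|Q'(\theta^\lo)[x]|,\,|\langle\theta^\lo,x\rangle_\alpha|\leq M,\ \ |x|_\alpha^2\leq Mn,\ \ \ell'(\theta)[x]\leq0\big\},\\
A^\hi&=\big\{y:\ \|y\|_\infty\leq M,\ \ \|y\|^2\leq R^2n\delta^2,\ \ |\ell'(\theta)[y]|\leq MN\rho\delta,\ \ \langle\theta^\hi,y\rangle\leq0\big\}.
\end{align*}
In each set, all conditions except the last are symmetric, and they hold together with probability at least $1/2$ when $M$ and $R$ are large. Hence both sets have Gaussian measure at least $1/4$.

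Put $t=M/c_*$ and $k=tv+(1-a)\theta^\lo/s$. By~\eqref{eq:s}, $|k|_\alpha\lesssim1$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\mathbb{P}(\zeta^\lo\in k+A^\lo)\geq\exp(-|k|_\alpha^2)\,\mathbb{P}(\zeta^\lo\in A^\lo)^2.
\]
So with probability at least a constant $p>0$, we have $\zeta=k+x+y$ with $x\in A^\lo$ and $y\in A^\hi$. The proposal is then
\[
\theta'=\big(\theta^\lo+stv+sx\big)+\big(a\theta^\hi+sy\big).
\]
We check that $\theta'\in\Gamma_\theta$.

The first bracket lies in $K^\lo$ by Lemma~\ref{lem:inward}, applied with step $st$ and perturbation $sx$. Indeed, $sM=c_*st$ and $|stv+sx|_\alpha^2\lesssim s^2n=o(s)$. The second bracket satisfies
\[
\|a\theta^\hi+sy\|^2\leq a^2R^2\delta^2+s^2R^2n\delta^2=R^2\delta^2.
\]
Thus $\theta'\in K$.

Let $\tilde\theta=\theta+s(tv+x+y)$. Taylor's formula, \eqref{eq:drift} and \eqref{eq:crude} give
\[
\ell(\tilde\theta)-\ell(\theta)\leq st(-cN\rho^2+Cn)+sMN\rho\delta+CNs^2.
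\]
We have $\theta'-\tilde\theta=-(1-a)\theta^\hi$. On the segment between these two points, the low-frequency part is a fixed element of $K^\lo$, and the high-frequency part has norm at most $2R\delta$. The value of $\rho$ there is at most $\rho(\theta)+Cs\lesssim\rho(\theta)$. Hence \eqref{eq:lip} and \eqref{eq:s} give
\[
\ell(\theta')-\ell(\tilde\theta)\lesssim N\rho\,s^2n\,\delta\lesssim sN\rho\delta.
\]
Adding these bounds and using Young's inequality, we obtain $\ell(\theta')-\ell(\theta)\leq C(sn+Ns^2)\leq C_2$.
\end{proof}

\begin{proof}[Proof of Part 3 of Theorem~\ref{thm:main}]
Let $\theta,\vartheta\in K$ satisfy $|\theta-\vartheta|_\alpha\leq ps$, and label them so that $\ell(\theta)\leq\ell(\vartheta)$. Their Gaussian proposals are within total variation distance $p/2$. The minimum of the two proposal densities therefore has mass at least $p/2$ on $\Gamma_\theta$. From either point, a proposal in $\Gamma_\theta$ is accepted with probability at least $\exp(-C_2)$. Hence
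\begin{equation}\label{eq:overlap}
\|\sP(\theta,\cdot)-\sP(\vartheta,\cdot)\|_{\mathrm{TV}}\leq1-\omega,\qquad\omega=\tfrac12p\exp(-C_2).
\end{equation}

For a Borel set $A\subseteq K$, write $\bar A=K\setminus A$ and define
\[
A_1=\{\theta\in A:\sP(\theta,\bar A)<\omega/2\},\qquad A_2=\{\theta\in\bar A:\sP(\theta,A)<\omega/2\},\qquad A_3=K\setminus(A_1\cup A_2).
\]
By~\eqref{eq:overlap}, the distance between $A_1$ and $A_2$ is at least $ps$. If both are nonempty, apply~\eqref{eq:cheeger} to $F=\min\{1,\operatorname{dist}(\cdot,A_1)/(ps)\}$, whose gradient vanishes almost everywhere on $A_1\cup A_2$. Since $s\sqrt n=\beta$, this gives
\[
\mu(A_3)\geq c\beta\min\{\mu(A_1),\mu(A_2)\}\geq c\beta\big(\min\{\mu(A),\mu(\bar A)\}-\mu(A_3)\big).
\]
The same inequalities are trivial if $A_1$ or $A_2$ is empty. By reversibility,
\[
\int_A\sP(\theta,\bar A)\,\ud\mu\geq\frac\omega4\mu(A_3)\geq c'\beta\,\mu(A)\mu(\bar A).
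\]
The inequality of Lawler and Sokal~\cite{lawler} turns this conductance bound into a spectral gap of at least $(c'\beta)^2/8$.

It remains to show that the spectrum is nonnegative, as in~\cite{rs}. Put $W=\mathbf{1}_K\exp(-\ell)$. Dropping the nonnegative contribution of rejections, we get
\begin{align*}
\Big(\int W\ud\Pi\Big)\langle F,\sP F\rangle_{L^2(\mu)}
&\geq\iint F(\theta)F(\theta')\min\{W(\theta),W(\theta')\}\,\sq(\theta,\ud\theta')\,\Pi(\ud\theta)\\
&=\int_0^\infty\big\langle F\mathbf{1}_{W>t},\sq(F\mathbf{1}_{W>t})\big\rangle_{L^2(\Pi)}\,\ud t.
\end{align*}
This is nonnegative because the Ornstein--Uhlenbeck operator $\sq$ is positive semidefinite. Together with Lemma~\ref{lem:event}, this completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mix}]
If $\nu\leq\Lambda\mu$, then Part~3 gives $\|\nu\sP^k-\mu\|_{\mathrm{TV}}\leq\sqrt\Lambda\exp(-c\beta^2k)$. By~\eqref{eq:crude}, the oscillation of $\ell$ on $K$ is $O(N)$. So $\Pi(\cdot\mid K)\leq\exp(CN)\mu$, which together with Part~1 proves the first claim.

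Now start from a point $\theta\in K$. By Lemma~\ref{lem:move}, a step from $\theta$ is accepted with probability at least $2\omega$. The time of the first acceptance is geometric and independent of the accepted point, whose law $\nu$ satisfies $\nu\leq\mathbf{1}_K\sq(\theta,\cdot)/(2\omega)$. By the reversibility of $\sq$,
\[
\frac{\ud\sq(\theta,\cdot)}{\ud\Pi}(\theta')=\frac{\ud\sq(\theta',\cdot)}{\ud\Pi}(\theta)\leq\beta^{-D}\exp\big(n|\theta|_\alpha^2/2\big).
\]
Thus $\nu\leq\Lambda\mu$ with $\ln\Lambda\lesssim N+D\ln N+n|\theta|_\alpha^2$. The probability of no acceptance in the first $\lfloor k/2\rfloor$ steps is at most $(1-2\omega)^{\lfloor k/2\rfloor}$. The second claim follows.
\end{proof}

\section{Construction of the Descent Field}\label{sec:field}

In this section we prove Theorem~\ref{thm:field}. The direction $h_\theta$ from~\eqref{eq:h} decreases the misfit, but it need not lie in $\cH^\alpha$, and it can increase high Sobolev norms. We first show that it points into $\cK$. We then replace it by directions toward smooth targets. The radius $R_2$ is chosen last, large enough to contain all these targets.

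\subsection{The Lifted Segment Points Inward}

Set $R_0=1+\sup_{\theta\in\BB_R}\|\theta\|_\infty$.

\begin{lemma}\label{lem:Q}
There are constants $c_3\in(0,1]$ and $C_3$ such that, for all $\theta_0\in\BB_S$ and all $\theta\in\cH^2$ with $\|\theta\|_\infty\leq R_0$,
\[
Q'(\theta)[h_\theta]\leq-c_3Q(\theta)+C_3.
\]
\end{lemma}
\begin{proof}
By Part~2 of Lemma~\ref{lem:pde}, $w=u_0/u$ satisfies $w\asymp1$ and $\|\nabla w\|_\infty\lesssim1$. Expanding $\Delta(wu)=f_0wu$ gives
\[
\Delta w=(f_0-f)w-2\nabla u\cdot\nabla w/u,
\]
so $\Delta w$ is bounded too. We have $Q'(\theta)[h_\theta]=2\langle\Delta f,\Delta((f_0-f)w)\rangle$, and
\[
\Delta((f_0-f)w)=-w\Delta f+w\Delta f_0+2\nabla w\cdot\nabla(f_0-f)+(f_0-f)\Delta w.
\]
Since $f_0-f$ vanishes on the boundary,
\[
\|\nabla(f_0-f)\|^2\leq\|f_0-f\|\|\Delta(f_0-f)\|\lesssim1+Q(\theta)^{1/2}.
\]
Therefore $Q'(\theta)[h_\theta]\leq-cQ+CQ^{1/2}(1+Q^{1/4})$, and Young's inequality finishes the proof.
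\end{proof}

Set $R_1=2+\max\{C_3/c_3,\ \sup_{\BB_R}Q\}$. Then \eqref{eq:margin} holds. For $\theta\in\cK$, the function $f_\theta-\Phi(0)$ is bounded in $\cH^2$, and $f_\theta$ takes values in a fixed compact subset of $\Phi(\mathbb{R})$. Hence $\cK$ is bounded in $\cH^2$. If $\theta_j\in\cK$ and $\theta_j\to\theta$ uniformly, it follows that
\begin{equation}\label{eq:conv}
\theta_j\to\theta\ \text{ in }W^{1,4},\qquad\Delta f_{\theta_j}\to\Delta f_\theta\ \text{ weakly in }L^2.
\end{equation}
In particular $\theta\in\cK$, and $\cK$ is compact in the uniform norm. Since $\alpha>2$, the ball $\BB_S$ is compact in $\cH^2$.

Choose $\tau\in(0,1/4]$ with $\tau\sup|\Phi''|\leq\frac12\min_{[-R_0,R_0]}\Phi'$. Then choose $t_*\in(0,1/2]$ such that $t_*\|h_\theta\|_\infty\leq\tau/2$ for all $(\theta,\theta_0)\in\cK\times\BB_S$. Put $\gamma=t_*c_3$ and
\[
\Psi(\theta,z)=Q'(\theta)[z-\theta]+\gamma Q(\theta),\qquad\theta\in\cK,\ z\in\cH^2.
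\]
Part~2 of Theorem~\ref{thm:field} is the inequality $\Psi(\theta,z(\theta))\leq\gamma(R_1-1)$. The function $\Psi$ is not continuous for uniform convergence of $\theta$. Its leading term, however, has a favorable sign.

\begin{lemma}\label{lem:usc}
Suppose $\theta_j\to\theta$ uniformly in $\cK$, $z_j\to z$ in $\cH^2$, and $\|z-\theta\|_\infty\leq\tau$. Then $\limsup_j\Psi(\theta_j,z_j)\leq\Psi(\theta,z)$.
\end{lemma}
\begin{proof}
All derivatives of $\Phi$ below are evaluated at $\theta$. Put $k=z-\theta$ and $\sigma=k\Phi''/\Phi'$, so that $|\sigma|\leq1/2$. Using $\Delta f=\Phi'\Delta\theta+\Phi''|\nabla\theta|^2$, we find
\[
\Delta(\Phi'k)=-(1-\sigma)\Delta f+\Xi,\qquad
\Xi=\Phi'\Delta z+2\Phi''\nabla\theta\cdot\nabla k+\big(k\Phi'''+(1-\sigma)\Phi''\big)|\nabla\theta|^2.
\]
Therefore
\[
\Psi(\theta,z)=-\int_\cO(2-2\sigma-\gamma)(\Delta f)^2+2\langle\Delta f,\Xi\rangle.
\]
The same identity holds for $(\theta_j,z_j)$. By~\eqref{eq:conv}, $\Xi_j\to\Xi$ strongly in $L^2$, so the last term converges. The weights $2-2\sigma_j-\gamma$ converge uniformly to a function that is at least $1/2$. The claim follows from the weak lower semicontinuity of a weighted $L^2$ norm.
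\end{proof}

\subsection{Targets Near the Truth}

For an integer $j_0$, define
\[
z_0=z_0(\theta,\theta_0)=\theta_0-P_{j_0}[(m_\theta-1)e],\qquad e=\theta-\theta_0.
\]
For fixed $j_0$, the map $\theta\mapsto z_0$ is bounded and Lipschitz from $(\cK,\|\cdot\|_\infty)$ to $\cH^\alpha$, uniformly in $\theta_0\in\BB_S$.

\begin{lemma}\label{lem:near}
There are $j_0$ and $\eta>0$ such that, whenever $(\theta,\theta_0)\in\cK\times\BB_S$ and $\|e\|_\infty<2\eta$,
\[
\|u'_\theta[z_0-\theta]+r_\theta\|\leq\tfrac12\|r_\theta\|,\qquad\|z_0\|_\infty\leq R_0-\tfrac12,\qquad\Psi(\theta,z_0)\leq\gamma(R_1-1).
\]
\end{lemma}
\begin{proof}
Write $m=m_\theta$. By~\eqref{eq:h},
\[
z_0-\theta=h_\theta+(I-P_{j_0})[(m-1)e].
\]
We bound the last term by duality. Let $|\chi|_2\leq1$ and $\tilde\chi=(I-P_{j_0})\chi$. Then
\[
|(m-1)\tilde\chi|_2\leq\|(m-1)\Delta\tilde\chi\|+2\|\nabla m\cdot\nabla\tilde\chi\|+\|\tilde\chi\Delta m\|\lesssim\|e\|_\infty+\|\tilde\chi\|_{W^{1,4}}.
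\]
The embedding $\cH^2\subset W^{1,4}$ is compact, so $\|\tilde\chi\|_{W^{1,4}}\leq\epsilon_{j_0}$, where $\epsilon_{j_0}\to0$ independently of $\chi$. Hence
\[
|(I-P_{j_0})[(m-1)e]|_{-2}\lesssim(\|e\|_\infty+\epsilon_{j_0})\,|e|_{-2}.
\]
By~\eqref{eq:newton} and Part~3 of Lemma~\ref{lem:pde}, the first inequality holds for large $j_0$ and small $\eta$. Fix such a $j_0$.

We have $|z_0-\theta_0|_\alpha\lesssim\|e\|_\infty^2$, which gives the second inequality for small $\eta$. Suppose the third fails for every $\eta$. Then it fails along a sequence of pairs with $\|e\|_\infty\to0$. By compactness, we may assume that $\theta_0$ converges in $\cH^2$ along this sequence, to some $\vartheta\in\BB_S$. Then $\theta\to\vartheta$ uniformly and $z_0\to\vartheta$ in $\cH^2$. Lemma~\ref{lem:usc} and \eqref{eq:margin} give
\[
\limsup\Psi(\theta,z_0)\leq\Psi(\vartheta,\vartheta)=\gamma Q(\vartheta)\leq\gamma(R_1-2),
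\]
which is a contradiction.
\end{proof}

\subsection{Targets Far from the Truth and Gluing}

\begin{lemma}\label{lem:far}
Let $(\theta,\theta_0)\in\cK\times\BB_S$ with $\theta\neq\theta_0$. There are $z\in\bigcup_jE_j$ with $\|z\|_\infty<R_0$, a number $c'>0$, and a neighborhood of $(\theta,\theta_0)$ in $\cK\times\BB_S$ for the uniform norm, such that every pair $(\vartheta,\vartheta_0)$ in this neighborhood satisfies
\[
\Psi(\vartheta,z)<\gamma(R_1-1),\qquad\langle u_\vartheta-u_{\vartheta_0},u'_\vartheta[z-\vartheta]\rangle<-c',\qquad|\vartheta-\vartheta_0|_{-2}>c'.
\]
\end{lemma}
\begin{proof}
Let $\tilde z=\theta+t_*h_\theta\in\cH^2$. At points where $|\theta(x)|\geq R_0-1/2$, the difference $e(x)$ has the sign of $\theta(x)$ and $|e(x)|\geq1/2$. Since $h_\theta=-m_\theta e$ with $m_\theta\asymp1$, and $t_*\|h_\theta\|_\infty\leq1/8$, it follows that $\|\tilde z\|_\infty<R_0$. Lemma~\ref{lem:Q} and \eqref{eq:newton} give
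\[
\Psi(\theta,\tilde z)\leq t_*C_3\leq\gamma(R_1-2),\qquad\langle r_\theta,u'_\theta[\tilde z-\theta]\rangle=-t_*\|r_\theta\|^2<0.
\]
Take $z=P_j\tilde z$ with $j$ large. As $P_j\tilde z\to\tilde z$ in $\cH^2$, we have $\|z\|_\infty<R_0$ and $\|z-\theta\|_\infty\leq\tau$, and the three required inequalities hold at $(\theta,\theta_0)$ for some $c'>0$. The first persists in a neighborhood by Lemma~\ref{lem:usc}. The other two persist by continuity in the uniform norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
The set of pairs in $\cK\times\BB_S$ with $\|\theta-\theta_0\|_\infty\geq\eta$ is compact. Cover it by finitely many open neighborhoods $U_1,\ldots,U_I$ from Lemma~\ref{lem:far}, with targets $z_1,\ldots,z_I$. Together with $U_0=\{\|\theta-\theta_0\|_\infty<2\eta\}$, they cover the compact metric space $\cK\times\BB_S$. Let $\psi_0,\ldots,\psi_I$ be a subordinate Lipschitz partition of unity, and define
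\[
z(\theta)=\psi_0(\theta,\theta_0)\,z_0(\theta,\theta_0)+\sum_{i=1}^I\psi_i(\theta,\theta_0)\,z_i.
\]
Choose $D_0\geq j_0$ such that $E_{D_0}$ contains $z_1,\ldots,z_I$. Choose $R_2\geq R+1$ such that $R_2-1$ bounds $|z_i|_\alpha$ for all $i\geq1$, and bounds $|z_0|_\alpha$ on $\cK\times\BB_S$. These choices do not depend on $\theta_0$. The map $z$ has the required range, and Part~4 holds by construction.

Each inequality in Parts 1--3 is a convex condition on $z(\theta)$. It therefore suffices to check it for each target on its own set $U_i$. On $U_0$, this follows from Lemma~\ref{lem:near} and Part~3 of Lemma~\ref{lem:pde}. On the finitely many other sets, it follows from Lemma~\ref{lem:far}, because there $|\theta-\theta_0|_{-2}\asymp1$ and $|z_i-\theta|_{-2}\lesssim1$.
\end{proof}

\section{Conclusion}

We proved that the Schr\"odinger posterior, conditioned on a data-independent set of overwhelming mass, has an isoperimetric constant of the same order as its Gaussian prior. As a consequence, pCN has a spectral gap that is polynomial in the sample size and uniform in the discretization dimension. The convex lifting enters only the analysis, where it supplies an inward descent direction at every incorrect potential. Two questions remain: i) whether the conditioning can be removed; and ii) whether a field as in Theorem~\ref{thm:field} exists for Darcy flow, for which we know of no convex lifting.

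\begin{thebibliography}{99}
\bibitem{stuart} A.~M. Stuart. Inverse problems: a Bayesian perspective. \emph{Acta Numerica}, 19, 2010.
\bibitem{nicklbook} R.~Nickl. \emph{Bayesian Non-linear Statistical Inverse Problems}. EMS Press, 2023.
\bibitem{cotter} S.~L. Cotter, G.~O. Roberts, A.~M. Stuart, and D.~White. MCMC methods for functions: modifying old algorithms to make them faster. \emph{Statistical Science}, 28, 2013.
\bibitem{hsv} M.~Hairer, A.~M. Stuart, and S.~J. Vollmer. Spectral gaps for a Metropolis--Hastings algorithm in infinite dimensions. \emph{Annals of Applied Probability}, 24, 2014.
\bibitem{bmnw} A.~S. Bandeira, A.~Maillard, R.~Nickl, and S.~Wang. On free energy barriers in Gaussian priors and failure of cold start MCMC for high-dimensional unimodal distributions. \emph{Philosophical Transactions of the Royal Society A}, 381, 2023.
\bibitem{nw} R.~Nickl and S.~Wang. On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. \emph{Journal of the European Mathematical Society}, 26, 2024. arXiv:2009.05298.
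\bibitem{wt} X.~Wang and Y.~Tang. Zeroth-order nonsmooth nonconvex optimization with convex liftings and its application to state-feedback $\mathcal{H}_\infty$ policy optimization. arXiv:2608.23178, 2026.
\bibitem{rs} D.~Rudolf and B.~Sprungk. On a generalization of the preconditioned Crank--Nicolson Metropolis algorithm. \emph{Foundations of Computational Mathematics}, 18, 2018.
\bibitem{kimrao} M.~Kim and V.~Rao. Spectral gap inheritance for Metropolis--Hastings with reversible proposals. arXiv:2611.02381, 2026.
\bibitem{alpw} C.~Andrieu, A.~Lee, S.~Power, and A.~Q. Wang. Explicit convergence bounds for Metropolis Markov chains: isoperimetry, spectral gaps and profiles. arXiv:2211.08959, 2022.
\bibitem{ls} L.~Lov\'asz and M.~Simonovits. Random walks in a convex body and an improved volume algorithm. \emph{Random Structures \& Algorithms}, 4, 1993.
\bibitem{bn} J.~Bohr and R.~Nickl. On log-concave approximations of high-dimensional posterior measures and stability properties in non-linear inverse problems. \emph{Annales de l'IHP, Probabilit\'es et Statistiques}, 60, 2024.
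\bibitem{altmeyer} R.~Altmeyer. Polynomial time guarantees for sampling based posterior inference in high-dimensional generalised linear models. Preprint, 2022.
\bibitem{swang} S.~Wang. Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability. arXiv:2601.09007, 2026.
\bibitem{jambhale} A.~Jambhale. Posterior consistency under dependent errors in non-linear inverse problems with applications to time evolution equations. arXiv:2610.07240, 2026.
\bibitem{zpt} Y.~Zheng, C.-F. Pai, and Y.~Tang. Benign nonconvex landscapes in optimal and robust control, Part II: Extended convex lifting. Preprint, 2024.
\bibitem{fhh} I.~Fatkhullin, N.~He, and Y.~Hu. Stochastic optimization under hidden convexity. arXiv:2401.00108, 2024.
\bibitem{ksv} G.~Koers, B.~Szab\'o, and A.~van der Vaart. Linear methods for non-linear inverse problems. Preprint, 2024.
\bibitem{kns} B.~Kaltenbacher, A.~Neubauer, and O.~Scherzer. \emph{Iterative Regularization Methods for Nonlinear Ill-Posed Problems}. De Gruyter, 2008.
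\bibitem{bbcg} D.~Bakry, F.~Barthe, P.~Cattiaux, and A.~Guillin. A simple proof of the Poincar\'e inequality for a large class of probability measures. \emph{Electronic Communications in Probability}, 13, 2008.
\bibitem{bl} D.~Bakry and M.~Ledoux. L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Inventiones Mathematicae}, 123, 1996.
\bibitem{gn} E.~Gin\'e and R.~Nickl. \emph{Mathematical Foundations of Infinite-Dimensional Statistical Models}. Cambridge University Press, 2016.
\bibitem{lawler} G.~F. Lawler and A.~D. Sokal. Bounds on the $L^2$ spectrum for Markov chains and Markov processes: a generalization of Cheeger's inequality. \emph{Transactions of the AMS}, 309, 1988.
\bibitem{gt} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\end{thebibliography}

\appendix

\section{Proofs of Auxiliary Lemmas}

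\subsection{Proof of Lemma~\ref{lem:pde}}\label{app:pde}

Let $\|\theta\|\leq M$, so that $\|f_\theta\|\lesssim1$. The maximum principle gives $0<u_\theta\leq\|g\|_\infty$, and hence $\|u_\theta\|_{H^2}\lesssim1$. It also gives $|V_\theta\psi|\leq(-\Delta)^{-1}|\psi|$ pointwise, so $\|V_\theta\psi\|_\infty\lesssim\|\psi\|$. From $\Delta V_\theta\psi=f_\theta V_\theta\psi-\psi$ we get $|V_\theta\psi|_2\asymp\|\psi\|$. Thus $V_\theta$ is an isomorphism from $L^2$ to $\cH^2$. Since it is self-adjoint, duality gives
\begin{equation}\label{eq:V}
\|V_\theta\psi\|\asymp|\psi|_{-2}\lesssim\|\psi\|_{L^1}.
\end{equation}
We insert these bounds in~\eqref{eq:resolvent} and~\eqref{eq:derivs}, and use that $\Phi'$ and $\Phi''$ are bounded. This gives the estimates for $u_\theta-u_\vartheta$, for $u'_\theta$ and for $u''_\theta$, including $\|u''_\theta[h,k]\|\lesssim\|h\|\|k\|$. Integrating the last bound along the segment from $\vartheta$ to $\theta$ completes Part~1.

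If $\|\theta\|_\infty\leq M$, then $u_\theta$ is bounded below by the solution for the constant potential $\Phi(M)$, which is positive on $\overline\cO$. As $\Delta u_\theta$ is bounded, the $L^p$ estimates of~\cite[Chapter~9]{gt} give $\|u_\theta\|_{W^{2,4}}\lesssim1$. This proves Part~2.

For Part~3, multiplication by $m\in H^2$ is bounded on $\cH^2$, and by duality on $\cH^{-2}$, with norm $O(\|m\|_{H^2})$. The functions
\[
\Phi'(\theta)u_\theta\qquad\text{and}\qquad u_\vartheta\int_0^1\Phi'(\vartheta+t(\theta-\vartheta))\,\ud t
\]
are bounded in $H^2$ and bounded below, so their reciprocals are bounded in $H^2$ as well. Part~3 now follows from \eqref{eq:resolvent}, \eqref{eq:derivs} and~\eqref{eq:V}.

\subsection{Proof of Lemma~\ref{lem:event}: The Event $\cE$}\label{app:event}

The Gagliardo--Nirenberg inequality gives
\[
\|G\|_\infty\lesssim\|G\|^{1-d/4}|G|_2^{d/4}\lesssim\delta^{-\kappa d/4}\|G\|_*.
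\]
So every point evaluation has norm at most $\sigma=C\delta^{-\kappa d/4}$ in the dual of the Hilbert space $(\cH^2,\|\cdot\|_*)$. The event $\cE$ says that two averages of independent centered vectors in this dual space have norm at most $\delta$. Each average has mean square norm at most $\sigma^2/N$.

Conditionally on the $X_i$, the first average is Gaussian. Its norm therefore exceeds $\delta$ with probability at most $\sqrt2\exp(-N\delta^2/(4\sigma^2))$. The norm of the second changes by at most $2\sigma/N$ when one $X_i$ is changed, so the bounded differences inequality gives a bound of the same form. Finally,
\[
N\delta^2/\sigma^2\asymp n\delta^{\kappa d/2}=N^{2d/((\alpha+2)(2\alpha+d))}.
\]

\subsection{Proof of Lemma~\ref{lem:event}: The Mass of $K$}\label{app:mass}

We use the standard comparison of a small-ball probability with a prior tail; see~\cite{nicklbook}. The constants in this subsection do not depend on $R$. Write a prior draw as $\theta=n^{-1/2}\sum_{k\leq D}\lambda_k^{-\alpha/2}\zeta_k\phi_k$ with independent standard normal $\zeta_k$.

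The variable $n|\theta^\lo|_\alpha^2$ is $\chi^2_J$. The variable $N\|\theta^\hi\|^2$ is a weighted sum of the $\zeta_k^2$ with weights $\delta^{-2}\lambda_k^{-\alpha}$, $J<k\leq D$. These weights are $O(1)$ and their sum is $O(n)$. Chernoff's bound gives
\begin{equation}\label{eq:tail}
\Pi(K^c)\leq\Pi\big(|\theta^\lo|_\alpha>R\big)+\Pi\big(\|\theta^\hi\|>R\delta\big)\leq\exp(Cn-cR^2n).
\end{equation}

Let $A_0\subset E_J$ be the symmetric box defined by $|\zeta_k|\leq(k/\lceil n\rceil)^{\alpha/d}$ for $k\leq J$. Its elements satisfy $\|\theta\|\lesssim\delta$ and $|\theta|_\alpha^2\leq2$. Since $j!\geq j^j\exp(-j)$, its prior probability is at least $\exp(-Cn)$. Let
\[
A=\{\theta:\ \theta^\lo\in P_J\theta_0+A_0,\ \ \|\theta^\hi\|\leq C_0\delta\},
\]
where $C_0$ is such that the second condition has probability at least $1/2$. Shifting a symmetric set by $P_J\theta_0$ multiplies its probability by at least $\exp(-nS^2/2)$. Hence $\Pi(A)\geq\exp(-Cn)$.

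For $\theta\in A$, Lemma~\ref{lem:pde}, \eqref{eq:interp} and \eqref{eq:bias} give $\|r_\theta\|\lesssim\delta$ and $|r_\theta|_2\lesssim\|\theta-\theta_0\|\lesssim\delta^{1-\kappa}$. Thus $\|r_\theta\|_*\lesssim\delta$. On $\cE$, \eqref{eq:emp} then gives $\ell(\theta)-\ell(\theta_0)\lesssim n$, and so
\[
\int\exp\big(\ell(\theta_0)-\ell(\theta)\big)\,\Pi(\ud\theta)\geq\exp(-Cn).
\]
The integrand is a likelihood ratio, so it has expectation one under the law of the data. By Markov's inequality, its integral over $K^c$ is at most $\exp(n)\Pi(K^c)$ with probability at least $1-\exp(-n)$. On the intersection of this event with $\cE$, \eqref{eq:tail} yields
\[
\|\mu-\Pi(\cdot\mid Z)\|_{\mathrm{TV}}=\Pi(K^c\mid Z)\leq\exp(Cn-cR^2n).
\]
For sufficiently large $R$, both this bound and \eqref{eq:tail} are at most $\exp(-n)$. Since $n\geq N^{2d/((\alpha+2)(2\alpha+d))}$, the total failure probability has the stated form.

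\end{document}
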